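\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newcommand{\Z}{{\bf Z}}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\rme}{{\rm e}}
\newcommand{\cX}{{\cal X}}
\newcommand{\lam}{\lambda}
\newcommand{\gam}{\gamma}
\newcommand{\del}{\delta}
\newcommand{\sig}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\Spec}{{\rm Spec}}
\newcommand{\SL}{{\rm SL}_2(\C)}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newcommand{\Proof}{\noindent\underline{Proof}\hskip 0.1in}
\title{SCHR\"ODINGER OPERATORS\\ WITH AN OPEN SET OF EIGENVALUES}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We construct one-dimensional Schr\"odinger operators, discrete and continuous, with arbitrarily small bounded complex potentials, for which an entire component of the complement of the essential spectrum consists of eigenvalues. Weyl's theorem therefore fails both for complex Jacobi matrices and for Sturm--Liouville operators with bounded complex potentials. The same construction realizes every analytic germ as a Weyl function on a disc in the resolvent set.
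\par
keywords: complex Jacobi matrix, complex potential, essential spectrum, point spectrum, Weyl's theorem, Weyl function.
\end{abstract}

\section{Introduction}

A complex potential can produce many more eigenvalues than a real one. Pavlov \cite{Pav} found rapidly decreasing potentials on the half-line whose eigenvalues accumulate at a positive energy, and Golinskii and Egorova \cite{GE} obtained the analogue for Jacobi matrices. B\"ogli \cite{Bog} showed that non-real eigenvalues can accumulate at every point of $[0,\infty)$; see also \cite{Cue}. In all of these examples the spectral points outside the essential spectrum are isolated. An operator with this property is said, following Coburn \cite{Cob}, to satisfy Weyl's theorem.

The general theory of complex Jacobi matrices and Sturm--Liouville operators \cite{Bec,DG,EE} leaves open whether the property always holds. Complex symmetry forces the Fredholm index to vanish, so the first four of the five essential spectra of Edmunds and Evans coincide \cite[Ch.~IX]{EE}. In each component of their common complement, either the spectrum is discrete or every point is an eigenvalue, and the fifth essential spectrum is larger exactly when the second alternative occurs. A degeneracy of this kind is excluded by hypothesis in \cite{Sta}, for example. Open sets of eigenvalues are known for shift operators, for certain point interactions \cite{Sie} and for non-Hermitian first order models \cite{Wan}. There are also unbounded potentials for which the spectrum is the whole plane \cite[Sect.~7]{DG}, but there the spectrum is produced by approximate eigenfunctions. As far as we know it has not been decided whether the point spectrum of a bounded complex Jacobi matrix, or of $-d^2/dt^2+V$ with $V$ bounded, can have an interior point at all.

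We prove that it can, and that the second alternative does occur. For every $\mu>0$ there is a potential with $\|V\|_\infty\leq\mu$ such that the Dirichlet operator $H$ on the half-line has an open disc of eigenvalues $\lam$. The eigenfunctions decay exponentially and each $H-\lam$ is Fredholm (Theorem~\ref{disc}). This holds for the difference operator and for the differential operator, and also on the whole line. It follows from Theorem~\ref{main}, which allows the initial data of the decaying solution to be any prescribed analytic function of $\lam$. The last section contains further consequences, and two restrictions on examples of this type.

The potential is a slowly modulated periodic one, whose spectral arcs nearly cross; for crossing arcs see \cite{PT}. The modulation makes the square of the decaying solution behave like $\exp(-\gam n+zn^{1+ia})$, where $z$ is the rescaled spectral parameter. The exponents $n^{1+ia}$ lie on a logarithmic spiral, and an explicit formula expands any analytic function of $z$ in the corresponding exponentials. The coefficients tell us how to correct the potential. Expansions of analytic functions in exponentials are classical \cite{Leo}. To make the correction exact we use exponentially accurate adiabatic normal forms, a technique due to Neishtadt \cite{Nei} and Nenciu \cite{Nen} among others, together with counterterms in the manner of Moser \cite{Mos}. We prove the versions that we need.

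\section{The setting}

We treat two operators together. In the discrete case
\[
(Hu)(t)=u(t+1)+u(t-1)+V(t)u(t),\qquad t=1,2,\ldots,
\]
acts on $l^2$ subject to $u(0)=0$, and integrals over $t$ are to be read as sums. In the continuous case
\[
Hu=-u''+Vu
\]
acts in $L^2(0,\infty)$ with domain $H^2\cap H^1_0$. The potential $V$ is bounded and complex-valued. By the essential spectrum we mean the set of $\lam$ for which $H-\lam$ fails to be Fredholm.

A solution means a solution of the difference or differential equation $Hu=\lam u$, with no boundary condition. Its data at $t$ are the column vector $\Psi(t)=(u(t+1),u(t))^T$ or $\Psi(t)=(u'(t),u(t))^T$ respectively. We call a non-zero solution uniformly decaying if there are $C,\alpha>0$ such that
\begin{equation}
|\Psi(t)|\leq C\rme^{-\alpha(t-s)}|\Psi(s)|\qquad\mbox{for all }t\geq s\geq0.\label{decay}
\end{equation}

\begin{lemma}\label{fred}
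Let $u$ be a uniformly decaying solution at $\lam$. If $u(0)\neq0$ then $\lam\notin\Spec(H)$. If $u(0)=0$ then $H-\lam$ is Fredholm, with kernel and cokernel of dimension one.
\end{lemma}

\Proof Let $\tilde u$ be a solution whose Wronskian with $u$ is $1$, chosen with $\tilde u(0)=0$ if $u(0)\neq0$. Write its data as $\tilde\Psi(t)=p(t)\Psi(t)+e(t)$ with $e(t)\perp\Psi(t)$, so that $|e(t)|=|\Psi(t)|^{-1}$. The transfer matrices across unit intervals and their inverses are uniformly bounded, so $|p(t+1)-p(t)|\leq C|\Psi(t)|^{-2}$. Summing and using (\ref{decay}) gives $|p(t)|\leq C|\Psi(t)|^{-2}$. Hence $|\tilde\Psi(t)||\Psi(t)|$ is bounded, and the kernel in
\[
g(t)=\int\tilde u(\min(s,t))\,u(\max(s,t))f(s)\,ds
\]
is $O(\rme^{-\alpha|t-s|})$. If $f$ is square integrable then so is $g$. It solves the inhomogeneous equation with right side $\pm f$, and $g(0)=\tilde u(0)\int uf$. Thus $f$ lies in the range of $H-\lam$ whenever this number vanishes.

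Since $\tilde\Psi$ grows exponentially, only multiples of $u$ can lie in the kernel. This proves the first statement. If $u(0)=0$ then $u$ spans the kernel, and Green's formula shows that $\int uf=0$ for every $f$ in the range. The range is therefore exactly this closed hyperplane.

\medskip
A cell of length $\ell$ is a bounded potential $v$ on $(0,\ell]$, and $\|v\|$ denotes its supremum norm. Its backward transfer matrix $M(v,\lam)\in\SL$ is defined by $\Psi(0)=M(v,\lam)\Psi(\ell)$. This is an entire function of $v$ and $\lam$. When cells are placed one after another, their matrices are multiplied in the same order.

\begin{lemma}\label{subm}
The derivative of $v\mapsto M(v,\lam)$ maps onto the tangent space of $\SL$. In the discrete case we assume here that $\ell\geq3$ and $v(2)\neq\lam$.
\end{lemma}

\Proof Let $u_1,u_2$ be the solutions whose initial data are the standard basis vectors. Variation of constants gives
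\[
\dot MM^{-1}=\pm\int\dot v\mat{u_1u_2}{u_2^2}{-u_1^2}{-u_1u_2}dt.
\]
If the derivative is not onto, some non-zero quadratic form in $u_1,u_2$ vanishes throughout the cell. Such a form is the product of two non-zero solutions. In the continuous case their zeros are isolated, which is a contradiction. In the discrete case one of them vanishes at two of the sites $1,2,3$. These must be $1$ and $3$, and then $v(2)=\lam$.

\section{Periodic cells}

From now on $\mu>0$ is fixed. We put $\lam_0=0$ in the discrete case and $\lam_0=1$ in the continuous case. We need cells whose transfer matrices equal the identity at $\lam_0$, and whose eigenvalues move in any chosen complex direction as $\lam$ varies.

\begin{lemma}\label{cell}
There are cells $v_w$ of a common length $\ell$ and matrices $P(w)\in\SL$, holomorphic in $w$ near $0$, such that $\|v_w\|<\mu$ and
\[
P(w)^{-1}M(v_w,\lam_0+z)P(w)=\mat{1+wz/2}{0}{0}{1-wz/2}+O(z^2).
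\]
Lemma~\ref{subm} applies to $v_0$ at $\lam_0$.
\end{lemma}

\Proof Let $\chi$ be the cell $(-1)^t$ of length $2$ in the discrete case, and the cell $\cos2t$ of length $\pi$ in the continuous case. Let $\Delta(\lam,\alpha)$ be the trace of $M(\alpha\chi,\lam)$. In the first case $\Delta=\lam^2-\alpha^2-2$, and in the second $\Delta(\lam,0)=2\cos(\pi\sqrt\lam)$. Thus $\Delta(\cdot,0)$ has a non-degenerate critical point at $\lam_0$, with value $-2$.

For small $\alpha$ this continues holomorphically to a critical point $\lam(\alpha)$, with critical value $\Delta_*(\alpha)$. The function $\Delta_*$ is not constant. In the discrete case this is clear. In the continuous case the first gap of the Mathieu equation is open for real $\alpha\neq0$ \cite{MW}, so $\Delta_*(\alpha)<-2$ for small such $\alpha$. By the open mapping theorem there are a large integer $p$ and an arbitrarily small $\alpha_0\neq0$ such that
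\[
\Delta_*(\alpha_0)=-2\cos(\pi/p),\qquad\Delta_*'(\alpha_0)\neq0.
\]
Put $s_0=\lam_0-\lam(\alpha_0)$. We may assume that $|\alpha_0|+|s_0|<\mu$.

The cell $\alpha\chi+s$ has trace $\Delta(\lam-s,\alpha)$. The Jacobian of
\[
(\alpha,s)\mapsto(\Delta,\partial_\lam\Delta)(\lam_0-s,\alpha)
\]
at $(\alpha_0,s_0)$ is $-\Delta_*'(\alpha_0)\,\partial_\lam^2\Delta\neq0$. We can therefore choose $\alpha$ and $s$ holomorphically in $w$ so that the trace at $\lam_0+z$ is
\[
-2\cosh\left(\frac{i\pi}{p}+\frac{wz}{4p}\right)+O(z^2).
\]
The eigenvalues $-\exp\{\pm(i\pi/p+wz/(4p)+O(z^2))\}$ are distinct, so the matrix is diagonalized by some holomorphic $P(w,z)\in\SL$. Let $v_w$ consist of $2p$ copies of this cell. The stated formula then holds with $P(w,z)$ in place of $P(w)$. Its right side is $I+O(z)$, so replacing $P(w,z)$ by $P(w)=P(w,0)$ affects only the error term. In the discrete case $s_0=0$ and $v_0(2)=\alpha_0\neq\lam_0$.

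\begin{proposition}\label{family}
There exist $K>0$, $0<\rho<1$, a bounded holomorphic map $P$ from $\{|w|<201\}$ into $\SL$, and cells $v=v(w,y,\gam,\xi,\eta)$ of length $\ell$ with $\|v\|<\mu$, having the following property. For
\[
|w|<200,\qquad|y|,\ |\gam|,\ |\xi|,\ |\eta|,\ |z|<\rho,
\]
the matrix $P(w)^{-1}M(v,\lam_0+Kz)P(w+y)$ is a scalar multiple of
\begin{equation}
G=\mat{\rme^{-\gam}+zw+zg_1}{\xi+zg_2}{\eta+zg_3}{1}.\label{G}
\end{equation}
Here the $g_j$ are bounded holomorphic functions of the six variables, and they vanish when $y=\gam=\xi=\eta=z=0$.

Moreover, the matrices in any bounded subset of $\SL$ can be written as $M(v_*,\lam_0)$, using cells $v_*$ of uniformly bounded length with $\|v_*\|<\mu$.
\end{proposition}

\Proof By Lemma~\ref{subm} there are cells $\chi_1,\chi_2,\chi_3$ such that $(p_j)\mapsto M(v_0+\sum p_j\chi_j,\lam_0)$ is a local biholomorphism onto a neighbourhood of $I$. The implicit function theorem gives holomorphic functions $p_j(w,y,\gam,\xi,\eta)$ near the origin such that, for $v=v_w+\sum p_j\chi_j$,
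\[
P(w)^{-1}M(v,\lam_0)P(w+y)=(\rme^{-\gam}-\xi\eta)^{-1/2}\mat{\rme^{-\gam}}{\xi}{\eta}{1}.
\]
By uniqueness $p_j(w,0,0,0,0)=0$. Now replace $\lam_0$ by $\lam_0+z$ on the left and divide by the lower right entry. The result has the form (\ref{G}), and Lemma~\ref{cell} gives the vanishing of the $g_j$. Substituting $w/K$, $y/K$, $Kz$ for $w,y,z$ preserves this form, and for large $K$ it gives the stated range of $w$.

The last statement follows by concatenation, because the powers of an open neighbourhood of $I$ form an increasing open cover of the connected group $\SL$.

\section{Exponentials on a spiral}

We fix the constants
\[
a=100,\qquad\varphi=10^{-4},
\]
and define
\[
\omega(x)=x^{1+ia},\qquad q(\tau)=\exp\frac{2\pi i\tau}{1+ia}\quad(0\leq\tau\leq1).
\]
Then $1\leq|q|\leq1.07$ and $|\arg q|\leq10^{-3}$. If $|\arg x|\leq\varphi$ then $|x^{\pm ia}|\leq1.02$.

For $r>0$ let ${\cal A}_r$ be the space of functions continuous on $|z|\leq1.2r$ and holomorphic inside, with the supremum norm. Given $F\in{\cal A}_r$ we put
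\[
\beta_F(x)=\int_0^1F\left(rq(\tau)x^{-ia}\right)rq(\tau)\,\rme^{-rq(\tau)x}\,d\tau.
\]
This is holomorphic on the sector $|\arg x|\leq\varphi$, $x\neq0$, where it satisfies
\begin{equation}
|\beta_F(x)|\leq2r\|F\|\,\rme^{-0.9r\,\re x}.\label{beta}
\end{equation}

\begin{lemma}\label{spiral}
If $|z|<r/2$ then
\[
\int_0^\infty\beta_F(x)\rme^{z\omega(x)}\,dx=F(z).
\]
\end{lemma}

\Proof We may expand $F$ and $\rme^{z\omega}$ in power series and integrate term by term, by absolute convergence. For $F(z)=z^k$ and $j\geq0$ we have
\begin{align*}
\int_0^\infty\beta_F\,\omega^j\,dx
&=\int_0^1(rq)^{k+1}\int_0^\infty x^{j+ia(j-k)}\rme^{-rqx}\,dx\,d\tau\\
&=\Gamma(1+j+ia(j-k))\,r^{(1+ia)(k-j)}\int_0^1\rme^{2\pi i\tau(k-j)}\,d\tau.
\end{align*}
This equals $k!$ if $j=k$ and vanishes otherwise.

\begin{lemma}\label{sum}
Let $r$ be sufficiently small and let $N$ be an integer with $1\leq N\leq1/r$. Then
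\[
\sum_{n\geq N}\beta_F(n)\rme^{z\omega(n)}=F(z)+\tilde F(z)\qquad(|z|<r/2),
\]
where $\tilde F$ depends linearly on $F$, is holomorphic for $|z|<2r$, and satisfies $|\tilde F|\leq CrN\|F\|$ there with an absolute constant $C$.
\end{lemma}

\Proof Put $f(x)=\beta_F(x)\rme^{z\omega(x)}$ and $x_0=N-1/2$, and let $\Gamma_\pm$ be the rays $x_0+\rme^{\pm i\varphi}[0,\infty)$. For $|z|<r/2$ the function $f$ decays exponentially between these rays. The residue theorem, in the form of the Abel--Plana formula, and Lemma~\ref{spiral} give the stated identity with
\[
\tilde F(z)=-\int_0^{x_0}f\,dx+\int_{\Gamma_+}\frac{f\,dx}{\rme^{-2\pi ix}-1}+\int_{\Gamma_-}\frac{f\,dx}{\rme^{2\pi ix}-1}.
\]
For $|z|<2r$ we have $|f(x)|\leq2r\|F\|\rme^{3r|x|}$. Since $x_0$ is a half-integer, the denominators have modulus at least $C^{-1}\exp(2\pi|x-x_0|\sin\varphi)$. Hence, if $3r<\pi\sin\varphi$, all three integrals are holomorphic for $|z|<2r$ and obey the required bound.

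\section{Slowly varying cells}

The construction uses one small parameter $\del>0$. We put
\[
\sig=\del^4,\quad h=\del^{-5},\quad N=\lceil\del^{-6}\rceil,\quad r=\del^7,\quad\gam=0.1r,\quad\kappa=0.7r.
\]
The relations which matter are
\[
\sig^2=\del r,\qquad rN=O(\del),\qquad h/N\leq\del,\qquad(\sig h)^{-1}=\del.
\]
We always assume that $\del$ is sufficiently small. Constants, including those implied by $O(\cdot)$, are independent of $\del$, $n$ and $z$, and of the functions $b$ and $F$ below. Put $\eps_n=2^{-n/(2h)}$. For any fixed $C$ and small $\del$,
\begin{equation}
n\eps_n\leq\del^{20}\rme^{-Crn}\qquad\mbox{for all }n\geq N.\label{tiny}
\end{equation}

We shall work with series whose successive terms are holomorphic on the shrinking sectors
\[
S_j=\{x:|\arg(x-(j+1)h)|<\varphi\},\qquad j\geq0.
\]
For $\alpha\in\R$ let $\cX_\alpha$ be the Banach space of sequences $f=(f_j)_{j\geq0}$, with $f_j(x,z)$ holomorphic on $S_j\times\{|z|<\sig\}$, for which
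\[
\|f\|_\alpha=\sum_{j\geq0}2^j\sup\left|\rme^{\alpha x}f_j(x,z)\right|<\infty.
\]
We define products by $(fg)_j=\sum_{\max(k,l)=j}f_kg_l$, so that partial sums multiply in the ordinary way. Then
\[
\|fg\|_{\alpha+\alpha'}\leq\|f\|_\alpha\|g\|_{\alpha'}.
\]
In particular $\cX=\cX_0$ is a commutative Banach algebra with identity; we write $\|f\|$ for its norm. A single function $f(x,z)$ on $S_0\times\{|z|<\sig\}$ is identified with $(f,0,0,\ldots)$.

For an integer $n\geq N$ put $J(n)=\lfloor n/(2h)\rfloor$. Then $n\in S_{J(n)+1}$, and we define
\[
f[n](z)=\sum_{j\leq J(n)}f_j(n,z).
\]
The map $f\mapsto f[n]$ is linear and multiplicative, and $|f[n]|\leq\|f\|_\alpha\rme^{-\alpha n}$. Finally we define a difference operator $D$ by
\[
(Df)_0=0,\qquad(Df)_{j+1}(x,z)=f_j(x+1,z)-f_j(x,z).
\]

\begin{lemma}\label{calc}
If $|\alpha|\leq r$ then $D$ has norm $O(1/h)$ on $\cX_\alpha$. If $f\in\cX$ then
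\[
f[n+1]=f[n]+(Df)[n]+O(\eps_n\|f\|).
\]
For every $g\in\cX$ there is a sequence $Z$ such that $\|Z\|_{-\alpha}\leq C\|g\|/\alpha$ for all $\alpha>0$ and
\[
Z[n+1]-Z[n]=g[n]+O(n\eps_n\|g\|).
\]
\end{lemma}

\Proof The disc of radius $h\sin\varphi$ about any point of $S_{j+1}$ lies in $S_j$. The weight $|\rme^{\alpha x}|$ varies on it by a bounded factor, because $rh\leq1$. Cauchy's estimate now gives the bound on $D$. In the second statement all terms cancel except those of index $J(n)$ and possibly $J(n)+1$, and these are $O(2^{-J(n)}\|f\|)$.

The operator $D_1$ defined by
\[
(D_1f)_0=0,\qquad(D_1f)_{j+1}(x,z)=\int_x^{x+1}f_j(s,z)\,ds-f_j(x,z)
\]
also has norm $O(1/h)$ on $\cX$. Put $f=(1+D_1)^{-1}g$ and $Z_j(x,z)=\int_{(j+1)h}^xf_j(s,z)\,ds$. Then $|Z_j|\leq2\,\re x\,\sup|f_j|$, which gives the bound on $\|Z\|_{-\alpha}$. As before, $Z[n+1]-Z[n]$ differs from $(f+D_1f)[n]=g[n]$ only by terms of index $J(n)$ or $J(n)+1$.

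\medskip
We now put
\[
w(x)=\omega(x+1)-\omega(x),\qquad y(x)=w(x+1)-w(x).
\]
On $S_0$ we have $90\leq|w|\leq110$ and $y=O(1/h)$. For $\xi,\eta\in\cX$ of norm at most $r$, formula (\ref{G}) defines a matrix $G$ with entries in $\cX$, the $g_j$ being expanded as power series in $\xi$ and $\eta$. The next result makes $G$ triangular, with a prescribed upper right entry. It is essential that $\xi$ and $\eta$ do not depend on $z$, since they will determine the potential.

\begin{proposition}\label{normal}
Let $\|b\|_\kappa\leq8\sig^2$. There exist $\xi,\eta,c,d\in\cX$, depending continuously on $b$, such that $\xi,\eta$ are independent of $z$ and $O(\sig^2)$, $c,d$ are $O(\sig)$, and
\[
Y=\mat{1}{-c}{-d}{1}G\mat{1}{c+Dc}{d+Dd}{1}
\]
satisfies $Y_{12}=b$ and $Y_{21}=0$. In the norm of $\cX$,
\begin{equation}
Y_{11}=1-\gam+zw+O(\sig^2),\qquad Y_{22}=1+O(\sig^2).\label{diag}
\end{equation}
If $Y^0$ is the matrix obtained for $b=0$ then
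\begin{equation}
\|Y_{11}-Y^0_{11}\|_\kappa+\|Y_{22}-Y^0_{22}\|_\kappa=O(\sig^2).\label{diff}
\end{equation}
\end{proposition}

\Proof We take as unknowns $U,W\in\cX$ with $\|U\|,\|W\|\leq r$, and define termwise
\[
\xi=U|_{z=0},\qquad c=\frac{U-\xi}{zw},\qquad\eta=W|_{z=0},\qquad d=-\frac{W-\eta}{zw}.
\]
By Schwarz's lemma the linear maps $U\mapsto c$ and $W\mapsto d$ have norm $O(1/\sig)$ on every $\cX_\alpha$. Write $c'=c+Dc$, $d'=d+Dd$ and $e=\rme^{-\gam}-1+zg_1$. Multiplying out gives $Y_{12}=U+R_1$ and $Y_{21}=W+R_2$, where
\begin{align*}
R_1&=zg_2+(1+zw)Dc+ec'-G_{21}cc',\\
R_2&=zg_3+Dd-ed-G_{12}dd'.
\end{align*}
By Proposition~\ref{family} we have $g_j=O(\sig)$. Hence $e$, $G_{12}$ and $G_{21}$ are $O(r)$, while $c,c',d,d'$ are $O(r/\sig)=O(\del^3)$.

Suppose that $(U,W)$ is changed within the ball by an amount $\zeta$, measured either in $\cX$ or in $\cX_\kappa$. In the same norm the $g_j$, $e$ and the entries of $G$ change by $O(\zeta)$. The elements $c,c',d,d'$ change by $O(\zeta/\sig)$, and $Dc,Dd$ change by $O(\zeta/(\sig h))=O(\del\zeta)$. It follows that $R_1$ and $R_2$ change by $O(\del\zeta)$. At $U=W=0$ they are $O(\sig^2)$. Therefore
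\[
(U,W)\mapsto(b-R_1,-R_2)
\]
is a contraction of the ball into itself. Its fixed point is $O(\sig^2)$ and depends continuously on $b$. This gives the bounds on $\xi,\eta,c,d$.

If we start the iteration at the fixed point for $b=0$, the first increment is $(b,0)$ and the later increments decrease geometrically in $\cX_\kappa$. The two fixed points thus differ by $O(\sig^2)$ in $\cX_\kappa$, and the corresponding values of $c,c',d,d'$ differ by $O(\sig)$ in that norm. Both (\ref{diag}) and (\ref{diff}) now follow from
\[
Y_{11}=G_{11}+G_{12}d'-cG_{21}-cd',\qquad Y_{22}=1+G_{21}c'-dG_{12}-G_{11}dc'.
\]

\section{A disc of eigenvalues}

\begin{theorem}\label{main}
Let $\mu>0$, and let $\Phi$ be a $\C^2$-valued function holomorphic near $\lam_0$ with $\Phi(\lam_0)\neq0$. There exists a potential $V$ with $\|V\|_\infty\leq\mu$ such that, for every $\lam$ in some open disc centred at $\lam_0$, the solution with initial data $\Psi(0)=\Phi(\lam)$ is uniformly decaying.
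\end{theorem}

\Proof Write $\lam=\lam_0+Kz$. We associate a potential with each $F\in{\cal A}_r$ satisfying $\|F\|\leq\del$, and then choose $F$ by a fixed point argument. Unless stated otherwise, pointwise estimates refer to the disc $|z|<1.5r$.

\medskip\noindent{\it The potential.} By (\ref{diag}) the element
\[
g=\log(Y^0_{11}/Y^0_{22})+\gam-zw
\]
of $\cX$ is $O(\sig^2)$. Let $Z$ be given by Lemma~\ref{calc}. For $k\geq1$ we have
\[
\|Z^k\|_{-\gam}\leq\|Z\|_{-\gam/k}^k\leq(Ck\del)^k.
\]
The exponential series therefore converges in $\cX_{-\gam}$, and $\|\rme^{-Z}\|_{-\gam}\leq2$. Put
\[
b=\beta_F(x)\,\rme^{\gam x}\,\rme^{-Z}\,Y^0_{22}.
\]
By (\ref{beta}), $\|b\|_\kappa\leq8r\del=8\sig^2$. Let $\xi,\eta,c,d,Y$ be given by Proposition~\ref{normal}. Since $\xi[n]$ and $\eta[n]$ are constants, we can define the cells
\[
v_n=v(w(n),y(n),\gam,\xi[n],\eta[n]),\qquad n\geq N.
\]
The last part of Proposition~\ref{family} provides a cell $v_*$, independent of $F$ and of length bounded independently of $\del$, such that $\|v_*\|<\mu$ and
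\begin{equation}
M(v_*,\lam_0)P(w(N))(0,1)^T=\Phi(\lam_0).\label{start}
\end{equation}
Let $V$ consist of $v_*,v_N,v_{N+1},\ldots$ in that order. We denote by $\Psi_n$ the data, at the left end of $v_n$, of the solution with $\Psi(0)=\Phi(\lam)$.

\medskip\noindent{\it Reduction to triangular matrices.} Put
\[
Q_n=P(w(n))\mat{1}{c[n]}{d[n]}{1},\qquad\theta_n=\frac{Y_{11}[n]}{Y_{22}[n]},\qquad b_n=\frac{b[n]}{Y_{22}[n]}.
\]
The matrices $Q_n^{\pm1}$ are uniformly bounded. By Proposition~\ref{family}, $Q_n^{-1}M(v_n,\lam)Q_{n+1}$ is a scalar multiple of
\[
A_n=\frac1{Y_{22}[n]}\mat{1}{-c[n]}{-d[n]}{1}G[n]\mat{1}{c[n+1]}{d[n+1]}{1}.
\]
Lemma~\ref{calc} and Proposition~\ref{normal} give
\[
A_n=B_n+O(\eps_n),\qquad B_n=\mat{\theta_n}{b_n}{0}{1}=I+O(r).
\]
The products of the triangular matrices are
\[
\Pi_n=B_N\cdots B_{n-1}=\mat{\Theta_n}{s_n}{0}{1},\qquad\Theta_n=\prod_{k=N}^{n-1}\theta_k,\qquad s_n=\sum_{k=N}^{n-1}\Theta_kb_k,
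\]
and $\|\Pi_n^{\pm1}\|\leq\rme^{C_1rn}$ for some constant $C_1\geq1$. The matrices $L_n=A_N\cdots A_{n-1}\Pi_n^{-1}$ satisfy $L_N=I$ and
\[
L_{n+1}=L_n\Pi_nA_n\Pi_{n+1}^{-1}=L_n\left(I+O(\eps_n\rme^{2C_1rn})\right).
\]
By (\ref{tiny}) they converge to a holomorphic limit $L$, and
\begin{equation}
L=I+O(\del^2),\qquad L_n^{-1}L=I+O(\rme^{-2C_1rn}).\label{L}
\end{equation}
By (\ref{start}) we have $Q_N^{-1}\Psi_N=(0,1)^T+O(\sig)$. Hence there is a holomorphic function $s_*(z)=O(\del^2)$ such that
\begin{equation}
\Psi_N\mbox{ is a non-zero multiple of }Q_NL\,(s_*,1)^T.\label{target}
\end{equation}

\medskip\noindent{\it The limit of $s_n$.} The definition of $b$ gives $\Theta_nb_n=\beta_F(n)\rme^{z\omega(n)}\nu_n$, where
\[
\nu_n=\Theta_n\exp\{\gam n-z\omega(n)-Z[n]\}\,\frac{Y^0_{22}[n]}{Y_{22}[n]}.
\]
Since $rN$ and $Z[N]$ are $O(\del)$, we have $\nu_N=1+O(\del)$. By (\ref{diff}) and the definition of $g$,
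\[
\theta_n=\exp\{-\gam+zw(n)+g[n]+O(\sig^2\rme^{-\kappa n})\},\qquad\frac{Y^0_{22}[n]}{Y_{22}[n]}=1+O(\sig^2\rme^{-\kappa n}).
\]
Using $w(n)=\omega(n+1)-\omega(n)$, Lemma~\ref{calc} and (\ref{tiny}), we obtain
\[
\nu_{n+1}/\nu_n=1+O(\sig^2\rme^{-\kappa n}).
\]
As $\sig^2/\kappa=O(\del)$, the $\nu_n$ converge to a holomorphic function $\nu$ with
\[
\nu=1+O(\del),\qquad\nu_n-\nu=O(\del\rme^{-\kappa n}).
\]
Lemma~\ref{sum} now shows that
\begin{equation}
\lim_{n\to\infty}s_n=\nu F+E\qquad(|z|<r/2),\label{limit}
\end{equation}
where
\[
E=\nu\tilde F+\sum_{n\geq N}\beta_F(n)\rme^{z\omega(n)}(\nu_n-\nu).
\]
The function $E$ is holomorphic and $O(\del^2)$ on the whole of the larger disc $|z|<1.5r$. Indeed $\tilde F=O(\del^2)$ there, and the $n$th term of the series is bounded by
\[
Cr\del^2\rme^{(-0.9+1.5-0.7)rn}=Cr\del^2\rme^{-0.1rn}.
\]

\medskip\noindent{\it The choice of $F$.} Define
\[
T(F)=(s_*-E)/\nu.
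\]
This function is holomorphic and $O(\del^2)$ on $|z|<1.5r$. By Montel's theorem $T$ maps the ball $\|F\|\leq\del$ of ${\cal A}_r$ into a compact subset of that ball. It is also continuous: $b$ and $\tilde F$ are bounded linear functions of $F$, each of $Q_n,A_n,B_n,\nu_n$ depends continuously on $b$, and the limits defining $L,\nu,E$ are uniform in $F$ and $z$. Schauder's theorem gives $F$ with $T(F)=F$. We fix this $F$ and the corresponding $V$. By (\ref{limit}), $s_n\to s_*$ for $|z|<r/2$.

\medskip\noindent{\it Decay.} Let $|z|<\gam/400$. From (\ref{diag}), (\ref{tiny}) and $|w|\leq110$ we get
\[
|\theta_n|\leq\rme^{-\gam/2},\qquad|\det A_n|\leq\rme^{-\gam/2}.
\]
The non-zero vectors $X_n=\Pi_n^{-1}L_n^{-1}L\,(s_*,1)^T$ satisfy $X_n=A_nX_{n+1}$. By (\ref{L}) they differ by $o(1)$ from $\Pi_n^{-1}(s_*,1)^T$. The second component of this last vector is $1$, and its first component is
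\[
\frac{s_*-s_n}{\Theta_n}=\sum_{k\geq n}\frac{\Theta_k}{\Theta_n}\,b_k.
\]
This tends to $0$, because $|\Theta_k/\Theta_n|\leq1$ and $b_k=O(\rme^{-\kappa k})$. Hence $|X_n|$ is bounded above and away from zero.

By (\ref{target}) and the definition of $A_n$ there are non-zero scalars $p_n$ such that $\Psi_n=p_nQ_nX_n$. They satisfy $Q_n^{-1}M(v_n,\lam)Q_{n+1}=(p_n/p_{n+1})A_n$. Taking determinants gives
\[
p_{n+1}^2\det Q_{n+1}=p_n^2\det Q_n\,\det A_n.
\]
Therefore $|\Psi_n|\leq C_\lam\rme^{-\gam(n-k)/4}|\Psi_k|$ for all $n\geq k\geq N$, with $C_\lam$ independent of $n$ and $k$. The cells $v_n$ have a common length and $V$ is bounded, so (\ref{decay}) follows.

\begin{theorem}\label{disc}
For every $\mu>0$, in both the discrete and the continuous case, there exists $V$ with $\|V\|_\infty\leq\mu$ having the following properties. The point $\lam_0$ lies outside the essential spectrum of $H$. If $\Omega$ is the component of the complement of the essential spectrum which contains $\lam_0$, then every point of $\Omega$ is an eigenvalue of $H$, and $H-\lam$ has index zero throughout $\Omega$.
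\end{theorem}

\Proof Apply Theorem~\ref{main} with $\Phi=(1,0)^T$. By Lemma~\ref{fred}, $H-\lam$ is Fredholm with index zero and one-dimensional kernel for all $\lam$ in a disc about $\lam_0$. The index is constant on $\Omega$. The dimension of the kernel is also constant, apart from isolated points at which it is larger \cite[Sect.~IV.5]{Kat}. The kernel is therefore non-zero at every point of $\Omega$.

\medskip
Thus Weyl's theorem fails for $H$, and in the notation of \cite{EE} the open set $\Omega$ is contained in $\sig_{e5}(H)\setminus\sig_{e4}(H)$. The disc produced by the proof is very small, and we have made no attempt to optimize its radius.

\section{Consequences and restrictions}

The boundary condition is not responsible for the phenomenon.

\begin{corollary}
For every $\mu>0$ there are Schr\"odinger operators on $l^2(\Z)$ and on $L^2(\R)$ with $\|V\|_\infty\leq\mu$ which have an open disc of eigenvalues disjoint from the essential spectrum.
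\end{corollary}

\Proof Extend the potential of Theorem~\ref{disc} to an even function, with $V(0)=0$, and extend the eigenfunctions to odd functions. Decoupling the two half-lines changes the resolvent by an operator of finite rank, so the essential spectrum is that of $H$.

\begin{corollary}
In the continuous case, for every bounded set $S\subset\C$ there is a bounded potential for which all points of $S$ are eigenvalues lying outside the essential spectrum.
\end{corollary}

\Proof Replacing $V(t)$ by $k^2V(kt)+s$, where $k>0$ and $s\in\C$, replaces $H$ by an operator unitarily equivalent to $k^2H+s$.

\medskip
For $\lam\notin\Spec(H)$ we define the Weyl function to be $u(1)/u(0)$ or $u'(0)/u(0)$, where $u$ is the square integrable solution. For a real potential it is classical that this function, given on any open set, determines $V$. For complex potentials it is locally arbitrary, and it need not determine any initial piece of $V$.

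\begin{corollary}
Let $m$ be holomorphic near $\lam_0$ and let $v$ be any cell. There is a bounded potential beginning with $v$ such that $\lam_0\notin\Spec(H)$ and the Weyl function equals $m$ near $\lam_0$.
\end{corollary}

\Proof Follow $v$ by the potential given by Theorem~\ref{main} for $\Phi(\lam)=M(v,\lam)^{-1}(m(\lam),1)^T$, and apply Lemma~\ref{fred}.

\medskip
The open set of eigenvalues is destroyed by arbitrarily small perturbations of rank one.

\begin{corollary}
In the discrete case of Theorem~\ref{disc}, any change in the single number $V(1)$ removes the whole of $\Omega$ from the spectrum.
\end{corollary}

\Proof Let $\lam\in\Omega$ and let $u$ be the eigenfunction of $H$, so that $u(1)\neq0$. An eigenfunction of the perturbed operator satisfies the original equation at all sites $t\geq2$. Its Wronskian with $u$ is constant and tends to zero, so it is a multiple of $u$. It then fails the equation at $t=1$. The perturbed operator minus $\lam$ is thus injective and Fredholm of index zero.

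\medskip
We end with two restrictions. The first shows that the discs cannot be made arbitrarily large in the discrete case. The second shows that stationary random potentials do not provide examples.

\begin{proposition}
In the discrete case the point spectrum of $H$ has logarithmic capacity at most $1$. In particular it contains no disc of radius greater than $1$.
\end{proposition}

\Proof The solution with $u(0)=0$ and $u(1)=1$ is given by $u(n+1)=p_n(\lam)$, where $p_n$ is a monic polynomial of degree $n$. The point spectrum is the increasing union of the compact sets $K_j=\{\lam:\sum_n|p_n(\lam)|^2\leq j\}$. A monic polynomial of degree $n$ has supremum at least ${\rm cap}(K)^n$ on a compact set $K$, so ${\rm cap}(K_j)\leq1$. Capacity is continuous along increasing unions. See \cite[Ch.~5]{Ran} for both facts.

\begin{proposition}
Let $V$ be a bounded random potential whose law is invariant under integer translations. Then almost surely the point spectrum of the half-line operator $H$ has empty interior.
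\end{proposition}

\Proof Fix a disc with rational centre and radius. Let $E_n$ be the event that all of its rational points are eigenvalues of the Dirichlet operator on $(n,\infty)$. A solution which is square integrable at infinity is unique up to a factor. If $E_n$ and $E_k$ both occurred, with $n<k$, then for each of these $\lam$ a non-zero solution would vanish at both $n$ and $k$. This is impossible, since such $\lam$ form a discrete set. The events $E_n$ are thus disjoint. They have equal probabilities, so $E_0$ has probability zero. There are only countably many discs to consider.

\end{document}
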